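# Multiplicity two in modular Jacobians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak m$ be an ordinary maximal ideal of the Hecke algebra of a modular Jacobian $J$, with residue characteristic $p$ and absolutely irreducible Galois representation $\rho$. We prove that $\rho$ occurs in $J[\mathfrak m]$ exactly twice if it is scalar on a decomposition group at $p$, and exactly once otherwise. There is no restriction on $p$ or on the level. This settles a question of Kilford and Wiese, previously answered for odd $p$ at minimal level. Along the way we show that every irreducible two-dimensional mod $2$ representation unramified at $2$ comes from a Katz form of weight one.

## 1. Introduction

Let $N\ge1$, and let $H\subset(\mathbb Z/N)^\times$ be a subgroup containing $-1$. Let $J=J_H(N)$ be the Jacobian of $X=X_H(N)$. The extreme cases are $J_0(N)$ and $J_1(N)$. Let $\mathbb T\subset\operatorname{End}J$ be generated by all Hecke and diamond operators. We write $T_\ell$ also when $\ell\mid N$.

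Let $\mathfrak m\subset\mathbb T$ be a maximal ideal whose residue field $k$ has characteristic $p$. It is *ordinary* if $T_p\notin\mathfrak m$. Put $G=\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$, let $G_p$ be a decomposition group at $p$, and let $\rho:G\to\mathrm{GL}_2(k)$ be the representation attached to $\mathfrak m$. If $\rho$ is absolutely irreducible, then
$$J[\mathfrak m]\cong\rho^{\oplus r}$$
for some $r\geq 1$ [BLR]. The problem of determining the *multiplicity* $r$ goes back to Mazur [Ma].

### Previous results

- Multiplicity one was proved in many cases by Mazur, Ribet, Gross, Edixhoven, Wiles and Buzzard [Ma, MR, Gr, Ed, Wi, Bu]. These results exclude the case where $\rho(G_p)$ is scalar.
- Kilford [Ki] found that multiplicity one fails for $p=2$ at the prime levels $431$, $503$ and $2089$.
- Wiese [W2] proved $r\ge2$ in the scalar case for odd $p$. For $p=2$ he proved it assuming that a corresponding weight one form exists.
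- Kilford and Wiese found $r=2$ in all 384 examples they computed. They asked whether, at prime tame level, the scalar case always gives $r=2$, or equivalently Gorenstein defect $2$ [KW, Question 1.9]. They report that Buzzard and Parson asked the same question.
- Calegari and Geraghty [CG, Theorem 4.8] used patching to prove $r=2$ in the scalar case when **$p$ is odd and the level is minimal**. This is the strongest earlier result I know. It does not cover $p=2$, where the phenomenon was discovered.

### New results

**Theorem A.** *Let $p$, $N$ and $H$ be arbitrary. Let $\mathfrak m$ be ordinary, with $\rho$ absolutely irreducible. Then*
$$r=\begin{cases}2&\text{if }\rho(G_p)\text{ consists of scalars},\\ 1&\text{otherwise.}\end{cases}$$

The theorem allows $p=2$, non-minimal levels, dihedral $\rho$, and any power of $p$ in $N$. In the setting of Kilford and Wiese, $\mathfrak m$ is ordinary and the Gorenstein defect is $2r-2$ [KW, Corollary 1.6]. So their question has a positive answer for every $p$, and the level need not be prime. We do not treat non-ordinary ideals. For those with $p\nmid N$, multiplicity one is already known [KW, Theorem 1.2].

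For odd $p$ we reduce the lower bound to Wiese's theorem. For $p=2$ we construct the weight one form whose existence he assumed.

**Theorem B.** *Let $\rho:G\to\mathrm{GL}_2(\overline{\mathbb F}_2)$ be continuous, irreducible and unramified at $2$, with conductor $M$. Then $\rho$ arises from a cuspidal Katz eigenform of weight one on $\Gamma_1(M)$.*

This is the weight one case, at $p=2$, of Edixhoven's refinement of Serre's conjecture. Given modularity [KhW], it follows from [Gr, Ed] when $\rho(\mathrm{Frob}_2)$ has distinct eigenvalues. The dihedral case is [W1]. The analogue for odd $p$ was completed in [CV]. I know of no published proof of the remaining case. As I recall, Calegari has discussed it on his blog by way of modularity lifting. The construction below is direct.

The method also works in characteristic zero. Let $\mathfrak h$ be Hida's ordinary cuspidal Hecke algebra of tame level $M$. Let $\mathcal H$ be the ordinary étale cohomology of the tower $X_1(Mp^n)$.

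**Theorem C.** *Let $p\ge5$ and $p\nmid M$. Let $f$ be a cuspidal weight one newform of level $M$ with $\rho_f(\mathrm{Frob}_p)$ scalar. Let $\mathfrak p\subset\mathfrak h$ be the prime attached to its $p$-stabilization. Then $\mathcal H_{\mathfrak p}/\mathfrak p\mathcal H_{\mathfrak p}$ has dimension $4$, the module $\mathcal H_{\mathfrak p}$ is not free, and $\mathfrak h_{\mathfrak p}$ has Cohen–Macaulay type $3$. In particular $\mathfrak h_{\mathfrak p}$ is not Gorenstein.*

Betina, Maksoud and Pozzi [BMP] obtain these conclusions assuming that two $p$-adic regulators do not vanish. The CM case was studied earlier in [BD]. Theorem C needs no such assumption, although it does not recover their presentation of the local ring.

### Method

The guiding idea comes from [BMP]. When Frobenius is scalar, the Galois representation does not determine an ordinary line. They treat that line as a parameter in $\mathbb P^1$, and show under their hypotheses that a Hida family through $f$ is determined by its line.

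We prove an analogous rigidity statement for torsion points: *a copy of $\rho$ in $J[\mathfrak m]$ is determined by its ordinary line.* The copies form a $\mathbb P^{r-1}$, which therefore embeds in $\mathbb P^1$.

Rigidity in [BMP] rests on $p$-adic transcendence. Here it comes from the unbounded denominators theorem of Calegari, Dimitrov and Tang [CDT]. That theorem has been applied to roots and lifts of modular functions by Yin (see [CLN]), by Chi, Liu and Nie for the Manin constant [CLN], and by Najman et al. for rational torsion [N+]. The factorization in Lemma 3.1 appears in [N+], and the argument of Lemma 4.1 appears in [CLN]. Theorem 4.2 is a relative of Vatsal's theorem on multiplicative subgroups [Va]. The additional local input here is Proposition 3.3, which holds at every level.

## 2. Conventions and quoted results

Fix embeddings of $\overline{\mathbb Q}$ in $\mathbb C$ and in $\overline{\mathbb Q}_p$. Write $\mathfrak H$ for the upper half plane, $\Gamma=\Gamma_H(N)$, $q=e^{2\pi iz}$ and $\theta=q\,d/dq$.

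We use the model of $X$ over $\mathbb Q$ whose function field consists of the modular functions with rational $q$-expansion. The cusp $\infty$ and the diamond operators are rational. The Galois group acts on functions through their coefficients.

Hecke operators act on $J=\operatorname{Pic}^0X$ through the correspondences whose multiplicative action on functions is
$$g|T_\ell=\prod_{i=0}^{\ell-1}g\Big(\frac{z+i}{\ell}\Big)\cdot(\langle\ell\rangle g)(\ell z).\tag{1}$$
If $\ell\mid N$, the last factor is omitted and we put $\langle\ell\rangle=0$ in $\mathbb T$. The other usual convention is conjugate to this one by $w_N$, so it gives the same multiplicities. For $\ell\nmid Np$, the Eichler–Shimura relation on $J[p^\infty]$ reads
$$\mathrm{Frob}_\ell^2-T_\ell\,\mathrm{Frob}_\ell+\ell\langle\ell\rangle=0 .$$

A function $g$ *represents* $x\in J[p]$ if $\operatorname{div}g=pD$ with $[D]=x$. It is unique up to constants and $p$-th powers. Since $X$ has a rational point, $g$ can be chosen over any field of definition of $x$. The function $g|T_\ell$ represents $T_\ell x$, and $g^\sigma$ represents $\sigma x$.

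Let $J[p]^{\mathrm{ord}}$ be the largest subgroup of $J[p]$ on which $T_p$ is bijective. Put
$$\Sigma=\ker\big(J[p]\to J_1(N)[p]\big).$$
Kummer theory embeds $\Sigma$ in $\operatorname{Hom}(H/\pm1,\mu_p)$. So $G$ acts on $\Sigma$ through the cyclotomic character.

We use the following standard facts [DI, §12]. Modular forms on $\Gamma_1(N)$ with coefficients in a number field have bounded denominators. The pairing $a_1(tf)$ identifies $S_2(\Gamma,\mathbb Z)$ with $\operatorname{Hom}(\mathbb T,\mathbb Z)$. The space $H^1(X,\mathbb Q)$ is free of rank two over $\mathbb T\otimes\mathbb Q$.

We also quote four theorems.

**(BLR)** [BLR, Theorem 1]. Let $\rho$ be an absolutely irreducible two-dimensional representation of a group over a field. Suppose that, in another representation, each element $\sigma$ is killed by the characteristic polynomial of $\rho(\sigma)$. Then that representation is a direct sum of copies of $\rho$. In our applications the hypothesis follows from Eichler–Shimura and Chebotarev.

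**(UBD)** [CDT, Theorem 1.0.1]. A holomorphic modular form of integral weight for a finite index subgroup of $\mathrm{SL}_2(\mathbb Z)$, with expansion in $\mathbb Z[[q]]$, is modular for a congruence subgroup.

**(Wo)** [Wo]. A congruence subgroup containing $-1$ and all $\mathrm{SL}_2(\mathbb Z)$-conjugates of $\left(\begin{smallmatrix}1&N\\0&1\end{smallmatrix}\right)$ contains $\Gamma(N)$.

**(W)** [W2, Corollary 4.4]. Let $p$ be odd, $p\nmid M$ and $J=J_1(Mp)$. Let $\mathfrak m$ be ordinary, with $\rho$ absolutely irreducible and unramified at $p$. If $\rho(\mathrm{Frob}_p)$ is scalar, then $r>1$.

Further quoted results are stated in §6 and §8, where they are used.

## 3. The $q$-expansion of a torsion point

Let $L$ be a nonarchimedean local field of characteristic zero, with integers $\mathcal O$ and uniformizer $\varpi$. Put
$$E=\operatorname{Frac}\mathcal O[[q]],\qquad \mathcal U=1+q\,\mathcal O[[q]].$$
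Every element of $\mathbb Q(X)$ is a quotient of modular forms with bounded denominators. Hence $L(X)\subset E$.

We have $\mathcal O[[q]]=\mathcal O[[1/j]]$. Weierstrass preparation in the variable $1/j$ gives
$$E^\times=L^\times\times\mathcal D\times\mathcal U,$$
where $\mathcal D\subset L(j)^\times$ is the free abelian group on the irreducible distinguished polynomials in $1/j$.

**Lemma 3.1.** *Suppose that $g\in L(X)^\times$ has divisor divisible by $p$. Then $g=cP^pu$ with $c\in L^\times$, $P\in\mathcal D$ and $u\in\mathcal U\cap L(X)$.*

*Proof.* An irreducible distinguished polynomial defines a $\mathbb Z$-valued valuation of $E$ that is trivial on $L$. Its restriction to $L(X)$ is an integer multiple of the valuation at a closed point of $X_L$. So its value on $g$ is divisible by $p$. This gives the factorization. Finally $u\in L(X)$ because $P\in L(j)$. ∎

For the rest of this section, $L/\mathbb Q_p$ is finite Galois and $J[p]$ is rational over $L$. By the lemma, every $x\in J[p]$ has a representative $u\in\mathcal U$. Projection to $\mathcal U$ is a homomorphism, so the class of $u$ modulo $\mathcal U^p$ depends only on $x$. We obtain a homomorphism
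$$\kappa:J[p]\to\mathcal U/\mathcal U^p .$$

Define endomorphisms $\mathcal N_\ell$ and $V_\ell$ of $\mathcal U$ by
$$(\mathcal N_\ell u)(q^\ell)=\prod_{\zeta^\ell=1}u(\zeta q),\qquad (V_\ell u)(q)=u(q^\ell).$$
Then
$$\kappa(T_\ell x)=\mathcal N_\ell\,\kappa(x)\cdot V_\ell\,\kappa(\langle\ell\rangle x).\tag{2}$$
For $\ell\mid N$ this is immediate from (1). Otherwise, let $u,u'\in\mathcal U$ represent $x$ and $\langle\ell\rangle x$, and write $\langle\ell\rangle u=c\,e^pu'$ with $c\in L^\times$ and $e\in L(X)^\times$. By (1), $u|T_\ell=c\,e(q^\ell)^p\cdot\mathcal N_\ell u\cdot V_\ell u'$, which gives (2).

Now put
$$f_x=\frac{\theta u}{u}\bmod\varpi=\sum_{n\ge1}a_n(x)q^n,\qquad \lambda(x)=a_1(x)\in\overline{\mathbb F}_p .$$
Both are additive in $x$. This is the $q$-expansion version of Serre's $d\log$ map, used in [Ma]. Define
$$J^+=\{x\in J[p]:\lambda(tx)=0\text{ for all }t\in\mathbb T\}.$$

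**Lemma 3.2.**

1. *$a_n(x)=\lambda(T_nx)$ for all $n\geq1$.*
2. *$\lambda(T_px)=\lambda(x)^p$, and $\lambda(\sigma x)=\sigma\lambda(x)$ for $\sigma\in G_p$.*
3. *$J^+$ is stable under $\mathbb T$ and $G_p$. On $J[p]/J^+$, inertia acts trivially and $\mathrm{Frob}_p$ acts as $T_p$.*

*Proof.* The logarithmic derivative of (2) gives
$$a_n(T_\ell x)=a_{n\ell}(x)+\ell\,a_{n/\ell}(\langle\ell\rangle x),$$
where the last term is zero if $\ell\nmid n$. Part 1 follows by induction from $T_nT_\ell=T_{n\ell}+\ell\langle\ell\rangle T_{n/\ell}$.

Write $u=\prod_{n\geq1}(1-c_nq^n)$ with $c_n\in\mathcal O$. The coefficients of $q$ and $q^p$ in $\theta u/u$ are $-c_1$ and $-c_1^p-pc_p$. So $a_p(x)=a_1(x)^p$. Also $u^\sigma\in\mathcal U$ represents $\sigma x$. This proves part 2.

Part 3 follows by applying part 2 to $tx$ for all $t\in\mathbb T$. ∎

The next result lifts a $p$-th root from the residue field to $\mathcal O$. It uses the contracting property of Coleman's norm operator $\mathcal N_p$.

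**Proposition 3.3.** *If $x\in J^+\cap J[p]^{\mathrm{ord}}$, then $\kappa(x)=1$.*

*Proof.* Put $B=J^+\cap J[p]^{\mathrm{ord}}$. This is a finite $\mathbb T$-module on which $T_p$ is bijective. Write $\mathcal N=\mathcal N_p$, $V=V_p$ and $\mathcal U_i=1+\varpi^iq\,\mathcal O[[q]]$.

Let $x\in B$ have representative $u\in\mathcal U$. Since $f_x=0$, the reduction of $u$ is a series in $q^p$, and hence a $p$-th power. So $\kappa(x)$ is the class of an element of $\mathcal U_1$.

For $i\ge1$ and $b\in q\,\mathcal O[[q]]$ we have
$$\prod_{\zeta^p=1}\big(1+\varpi^ib(\zeta q)\big)\equiv1+\varpi^i\sum_{\zeta^p=1}b(\zeta q)\pmod{\varpi^{2i}},$$
and the sum is divisible by $p$. Hence $\mathcal N\mathcal U_i\subset\mathcal U_{i+1}$. By the binomial series, $\mathcal U_i\subset\mathcal U^p$ once $p^2\mid\varpi^i$. So there is an $n$ with $\mathcal N^{n+1}\kappa(B)=1$.

Since $\mathcal NVu=u^p$, formula (2) gives $\mathcal N\kappa(T_px)=\mathcal N^2\kappa(x)$. By iteration,
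$$\mathcal N\kappa(T_p^nx)=\mathcal N^{n+1}\kappa(x)=1\qquad(x\in B).$$
As $T_p^nB=B$, we get $\mathcal N\kappa(B)=1$.

Formula (2) now reads $\kappa(T_px)=V\kappa(\langle p\rangle x)$ on $B$. Therefore $\kappa(B)\subset V^m\kappa(B)$ for every $m$. For $u$ as above, this gives $w_m\in\mathcal U$ with $u\equiv w_m^p\pmod{q^{p^m}}$. The unique $p$-th root of $u$ in $1+qL[[q]]$ is congruent to $w_m$ modulo $q^{p^m}$ for every $m$. So it lies in $\mathcal U$. ∎

## 4. Rigidity

If $g$ represents a point of $J[p]$, then $g$ has a meromorphic $p$-th root on $\mathfrak H$.

**Lemma 4.1.** *Let $g$ represent $x\in J[p]$. If $y=g^{1/p}$ is invariant under a congruence subgroup, then $x\in\Sigma$.*

*Proof.* There is a character $\chi:\Gamma\to\mu_p$ with $y\circ\gamma=\chi(\gamma)y$. At each cusp the order of $g$ is divisible by $p$, so $\chi$ is trivial on the stabilizer of that cusp. By (Wo), $\ker\chi$ contains $\Gamma(N)$. It also contains $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and hence $\Gamma_1(N)$. So $y$ is a function on $X_1(N)$. ∎

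**Theorem 4.2.** *Every $G$-stable subgroup of $J^+\cap J[p]^{\mathrm{ord}}$ is contained in $\Sigma$.*

*Proof.* Let $x$ lie in such a subgroup. By Proposition 3.3,
$$\kappa(\sigma x)=1\quad\text{for all }\sigma\in G.\tag{3}$$
Choose a Galois number field $K$ over which $J[p]$ is rational, and a representative $g\in K(X)$ of $x$. Multiply $g$ by a constant and by the $p$-th power of a polynomial in $j$, so that $g$ is holomorphic on $\mathfrak H$ and $g=q^{pm}(1+\cdots)$. Then $g\Delta^n$ is a modular form for large $n$, so $g$ has bounded denominators. Let
$$y=q^m(1+\cdots)\in K((q))$$
be the $p$-th root of $g$.

*Step 1: $y$ has bounded denominators.* Let $v$ be a finite place of $K$. Apply Lemma 3.1 over $K_v$ to write $g=cP^pu$.

We claim that $u\in\mathcal U^p$. If $v\nmid p$, then $\mathcal U^p=\mathcal U$. If $v\mid p$, the embedding $K\to K_v$ can be identified with the fixed $p$-adic embedding composed with some $\sigma\in G$. The class of $u$ is then $\kappa(\sigma x)$, which is trivial by (3).

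Write $u=w^p$. The quotient $y/(Pw)\in K_v((q))$ has constant $p$-th power, so it is constant. Thus $y\in E$. The ring $\mathcal O_v[[q]][1/(q\varpi)]$ is integrally closed in $E$ and contains $y^p$. So it contains $y$, and the coefficients of $y$ are bounded at $v$.

For all but finitely many $v$ we have $v\nmid p$ and $q^{-pm}g\in\mathcal U$. At these places $y$ is integral. Hence $dy\in\mathcal O_K((q))$ for some integer $d\ge1$.

*Step 2: $y$ is invariant under a congruence subgroup.* Each conjugate $y^\sigma$ is the expansion of a holomorphic $p$-th root of $g^\sigma$ on $\mathfrak H$. This root is invariant under a finite index subgroup of $\Gamma$ and is meromorphic at the cusps. For $b\in\mathcal O_K$, the function
$$d\sum_{\sigma\in\operatorname{Gal}(K/\mathbb Q)}\sigma(b)\,y^\sigma$$
has expansion in $\mathbb Z((q))$. After multiplication by a power of $\Delta$, (UBD) applies. So this function is invariant under a congruence subgroup. As $b$ runs through an integral basis, these functions span a $K$-space containing $y$.

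Lemma 4.1 now gives $x\in\Sigma$. ∎

## 5. The upper bound

Let $\mathfrak m$ be ordinary, and let $a\in k^\times$ be the image of $T_p$. Let $\eta:G_p\to k^\times$ be the unramified character with $\eta(\mathrm{Frob}_p)=a$. Put
$$Q=J[\mathfrak m]/(J[\mathfrak m]\cap J^+).$$
By Lemma 3.2, $G_p$ acts on $Q$ through $\eta$.

For $x\in J[\mathfrak m]$, define $\phi_x\in\operatorname{Hom}_{\mathbb F_p}(k,\overline{\mathbb F}_p)$ by $\phi_x(t)=\lambda(tx)$.

**Lemma 5.1.** *The map $Q\otimes_{\mathbb F_p}\overline{\mathbb F}_p\to\operatorname{Hom}_{\mathbb F_p}(k,\overline{\mathbb F}_p)$ induced by $x\mapsto\phi_x$ is injective. Hence $\dim_kQ\le1$.*

*Proof.* The map is injective on $Q$ by definition. By Lemma 3.2, each $\phi_x$ is fixed by the Frobenius-semilinear operator
$$\phi\longmapsto\big(t\mapsto\phi(a^{-1}t)^p\big).$$
Fixed vectors that are independent over $\mathbb F_p$ are independent over $\overline{\mathbb F}_p$. Indeed, take a shortest relation with one coefficient equal to $1$, apply the operator, and subtract. ∎

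**Proposition 5.2.** *Suppose that $\rho$ is absolutely irreducible. Then $\dim_kQ=1$, and the natural map*
$$\operatorname{Hom}_{k[G]}(\rho,J[\mathfrak m])\longrightarrow\operatorname{Hom}_{k[G_p]}(\rho,Q)\tag{4}$$
*is injective. Consequently $r\le2$, and $r=1$ unless $\rho|_{G_p}=\eta\oplus\eta$.*

*Proof.* An element of the kernel has $G$-stable image in $J^+\cap J[p]^{\mathrm{ord}}$. By Theorem 4.2 the image lies in $\Sigma$, where $G$ acts by a character. So the element is zero.

The source of (4) has dimension $r\ge1$, so $Q\ne0$. The target has dimension at most $2$, with equality only if $G_p$ acts on $\rho$ through $\eta$. ∎

This is the rigidity statement of the introduction. A copy of $\rho$ in $J[\mathfrak m]$ meets $J^+$ in a line, and the position of that line in $\rho$ determines the copy.

We record three consequences. In the first two, $\rho$ is absolutely irreducible.

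**(5a)** If $\rho(G_p)$ is scalar, then $\rho|_{G_p}=\eta\oplus\eta$, because $\eta$ is a quotient of $\rho|_{G_p}$. In particular $\rho$ is unramified at $p$.

**(5b)** Fix $k\subset\overline{\mathbb F}_p$, and let $f=\sum(T_n\bmod\mathfrak m)q^n$ be the associated eigenform. Then $f$ is an $\overline{\mathbb F}_p$-linear combination of the $f_x$ with $x\in J[\mathfrak m]$. Indeed, the map of Lemma 5.1 is bijective, and $a_n(x)=\phi_x(T_n)$.

**(5c)** Let $J=J_1(N)$, and let $\mathfrak m$ be any ordinary ideal, possibly Eisenstein. Then the Pontryagin dual $J[\mathfrak m]^\vee$ is a cyclic $k[G]$-module. To see this, consider the submodule generated by $Q^\vee$. Its annihilator in $J[\mathfrak m]$ is $G$-stable and lies in $J^+$. It is zero by Theorem 4.2, since $\Sigma=0$.

## 6. Weight one forms modulo 2

In this section $p=2$ and $M\ge5$ is odd. Put $\mathbb F=\overline{\mathbb F}_2$ and $W=W(\mathbb F)$, and let $\sigma$ be the Frobenius automorphism of $W$.

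### Standard facts

We use the following from [DR], [Ka] and [Gr].

The curve $X_1(M)$ has a smooth proper model over $\mathbb Z_2$, with completion $\mathbb Z_2[[q]]$ along $\infty$. Let $\mathcal X$ be its base change to $W$, and let $\overline X$ be the special fibre.

The curve $X_1(2M)$ has a regular model $\mathcal X'$ over $W$. Its special fibre is reduced and consists of two smooth curves crossing transversally at the supersingular points. The maps $z\mapsto z$ and $z\mapsto2z$ extend to $\pi_1,\pi_2:\mathcal X'\to\mathcal X$. Let $C$ be the component through $\infty$. Then $\pi_1$ identifies $C$ with $\overline X$, and $\pi_2|_C$ is the Frobenius endomorphism.

Let $\mathcal M_i=H^0(\overline X,\omega^i)$ be the space of Katz forms of weight $i$. The cusp forms in $\mathcal M_2$ are
$$H^0(\overline X,\Omega^1)=S_2(\Gamma_1(M),\mathbb Z)\otimes\mathbb F .$$
The Hasse invariant $A\in\mathcal M_1$ has expansion $1$. Its zeros are the supersingular points, and they are simple.

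Multiplication by $A$ and the map $V:h\mapsto h(q^2)=(h^{\sigma^{-1}})^2$ are injections $\mathcal M_1\to\mathcal M_2$. They commute with the diamond operators and with $T_\ell$ for odd $\ell$. We call these the *odd operators*.

Write $U(\sum b_nq^n)=\sum b_{2n}q^n$. In weight two, $T_2=U$. In weight one there is an operator $T_2$, commuting with the odd operators and given on expansions by $U+\langle2\rangle V$ [Gr, §4].

**Lemma 6.1.** *The kernel of $\theta$ on $\mathcal M_1$ is $\mathbb FA$. The kernel of $\theta$ on $\mathcal M_2$ is $V\mathcal M_1$.*

*Proof.* If $h\in\mathcal M_i$ and $\theta h=0$, then $d(h/A^i)=0$. So $h/A^i=\varphi^2$ for a rational function $\varphi$. If $i=1$, then $\varphi^2$ has at most simple poles, so it is constant. If $i=2$, then $h$ is the square of $A\varphi\in\mathcal M_1$. The reverse inclusions are clear. ∎

### The construction

The operator $\psi$ below is the logarithmic form of a $p$-derivation, as in Buium's work.

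**Proposition 6.2.** *Let $x\in J_1(M)[2]$ be fixed by inertia at $2$. Then there is $h_x\in\mathcal M_1$ with $\theta h_x=\theta f_x$.*

*Proof.* Let $g$ be a rational function on $\mathcal X$ that is a unit at the generic point of $\overline X$. Put
$$\Psi(g)=\frac{\pi_2^*(g^\sigma)}{\pi_1^*(g)^2}.$$
This function restricts to $1$ on $C$, because $\pi_2|_C$ is Frobenius. Since $2$ is a uniformizer along $C$, we may define
$$\psi(g)=\frac{\Psi(g)-1}{2}\Big|_C\in\mathbb F(\overline X).$$
The map $\Psi$ is multiplicative, so $\psi(gg')=\psi(g)+\psi(g')$. In particular $\psi$ kills squares.

The point $x$ is rational over an unramified extension of $\mathbb Q_2$. By Lemma 3.1 it has a representative $g\in1+qW[[q]]$. The divisor of $g$ on $\mathcal X$ is horizontal and even.

*Poles.* Let $P$ be a closed point of $\overline X=C$. The ring $\mathcal O_{\mathcal X,P}$ is factorial, so $g$ is a square times a unit $g_P$ of this ring. Thus $\psi(g)=\psi(g_P)$.

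The function $g_P^\sigma$ is a unit at $\sigma(P)=\pi_2(P)$. Hence $\Psi(g_P)-1$ lies in $\mathcal O_{\mathcal X',P}$. It vanishes on $C$, so it is divisible by a local equation $v$ of $C$.

If $P$ is not supersingular, we may take $v=2$, and $\psi(g)$ is regular at $P$. If $P$ is supersingular, then $2=vv'$, where $v'$ restricts to a uniformizer on $C$. In that case $\psi(g)$ has at most a simple pole at $P$. Therefore
$$h_x:=A\,\psi(g)\in\mathcal M_1 .$$

*Expansion.* Write $g^\sigma(q^2)/g(q)^2=1+2s(q)$ with $s\in W[[q]]$. Then $s$ reduces to the expansion of $h_x$. Put $F=\theta g/g$. Taking logarithmic derivatives and dividing by $2$ gives
$$\frac{\theta s}{1+2s}=F^\sigma(q^2)-F(q).$$
Reduce modulo $2$ and compare odd powers of $q$. The series $h_x$ and $f_x$ have the same coefficients in odd degrees, which means that $\theta h_x=\theta f_x$. ∎

**Proposition 6.3.** *Let $\mathfrak m$ be an ordinary maximal ideal for $J_1(M)$, with $\rho$ absolutely irreducible and unramified at $2$. Let $f=\sum a_nq^n$ be its eigenform over $\mathbb F$, with character $\varepsilon$.*

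*Then there is a normalized cuspidal eigenform $h\in\mathcal M_1$ with the same eigenvalues as $f$ for the odd operators. The plane $\mathbb FAh\oplus\mathbb FVh$ contains $f$ and is stable under $T_2$. On this plane $T_2$ is not scalar and has determinant $\varepsilon(2)$.*

*Proof.* By (5b) and Proposition 6.2, there is $h_0\in\mathcal M_1$ with $\theta h_0=\theta f$. By Lemma 6.1, $Ah_0-f\in V\mathcal M_1$.

Let $t$ be an odd operator, with eigenvalue $t_f$ on $f$. Then $A(t-t_f)h_0\in V\mathcal M_1$, so $(t-t_f)h_0$ is killed by $\theta$. By Lemma 6.1,
$$(t-t_f)h_0\in\mathbb FA.$$

There is a prime $\ell\equiv1\pmod{2M}$ with $a_\ell\ne0$. Otherwise every element of $\rho(G_{\mathbb Q(\zeta_M)})$ would have trace $0$ and determinant $1$. This group would then be a normal $2$-subgroup of $\rho(G)$, hence trivial by irreducibility. So $\rho(G)$ would be abelian, which is impossible.

For such an $\ell$, the operator $T_\ell$ multiplies the constant term at every cusp by $1+1=0$, and it kills $A$. Hence
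$$h=a_\ell^{-1}T_\ell h_0$$
is cuspidal and has the required eigenvalues. It satisfies $\theta h=\theta f$, so $a_1(h)=1$.

Let $\mathcal E_i\subset\mathcal M_i$ be the simultaneous eigenspace of the odd operators with these eigenvalues. An element of $\mathcal E_i$ with $a_1=0$ has $a_n=0$ for all odd $n$, so $\theta$ kills it. Since $A\notin\mathcal E_1$, Lemma 6.1 gives
$$\mathcal E_1=\mathbb Fh,\qquad\mathcal E_2=\mathbb FAh\oplus\mathbb FVh .$$
In particular $f$ lies in the stated plane, and $T_2h=bh$ for some $b\in\mathbb F$. It follows that
$$U(Vh)=Ah,\qquad U(Ah)=b\,Ah-\varepsilon(2)Vh .$$
This proves the remaining assertions. ∎

*Proof of Theorem B.* The Serre weight of $\rho$ is $2$. By [KhW, Theorem 1.2], $\rho$ arises from $S_2(\Gamma_1(M))$, and in particular $M\geq5$. If the corresponding maximal ideal contained $T_2$, then $\rho|_{G_2}$ would be absolutely irreducible by Fontaine's theorem [Ed, Theorem 2.6]. That is impossible for an unramified representation. So the ideal is ordinary, and Proposition 6.3 applies. ∎

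## 7. The lower bound

Assume that $\mathfrak m$ is ordinary, that $\rho$ is absolutely irreducible, and that $\rho(G_p)$ is scalar. By (5a), $\rho$ is unramified at $p$. To finish the proof of Theorem A, we must show that $r\ge2$.

To compare levels, we regard $\mathfrak m$ as an ideal in the polynomial ring on the symbols $T_\ell$ and $\langle d\rangle$. By (1), pullback is Hecke-equivariant between levels having the same prime divisors.

### Step 1: reduction to $J_1(N)$

**Lemma 7.1.** *Suppose that $\langle d\rangle-1\in\mathfrak m$ for all $d\in H$. Then pullback gives an isomorphism $J_H(N)[\mathfrak m]\cong J_1(N)[\mathfrak m]$.*

*Proof.* Put $Z=J_1(N)[\mathfrak m]$ and $G'=G_{\mathbb Q(\zeta_{2p})}$. The field $\mathbb Q(\zeta_{2p})$ is totally ramified at $p$, so $\rho(G')=\rho(G)$. The module $Z\otimes_{\mathbb F_p}\overline{\mathbb F}_p$ is a sum of conjugates of $\rho$. Therefore:

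$(*)$ $G'$ does not act through an abelian group on any nonzero $\mathbb F_p[G]$-subquotient of $Z$.

Let $F\subset F_1$ be the function fields of $X_H(N)$ and $X_1(N)$ over $\overline{\mathbb Q}$, and put $\overline H=H/\pm1$. Inflation and restriction give a $G$-equivariant exact sequence
$$F^\times/F^{\times p}\to(F_1^\times/F_1^{\times p})^{\overline H}\to H^2(\overline H,\mu_p).$$
The module $Z$ lies in the middle term. The group $G$ acts on the last term by the cyclotomic character, so $Z$ maps to zero there by $(*)$. Thus the preimage $B\subset F^\times/F^{\times p}$ of $Z$ surjects onto $Z$.

Modulo $p$, the divisor of an element of $B$ is supported at points where the ramification index of $X_1(N)\to X_H(N)$ is divisible by $p$. Such a point is a cusp, or has $j=1728$ with $p=2$, or has $j=0$ with $p=3$. Cusps are defined over $\mathbb Q(\zeta_N)$. By complex multiplication, the other points are defined over abelian extensions of $\mathbb Q(\zeta_{2p})$.

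Let $B_0=B\cap J_H(N)[p]$, which is the kernel of the divisor map modulo $p$. We have shown that $G'$ acts on $B/B_0$ through an abelian group. By $(*)$, $B_0$ still surjects onto $Z$. We obtain an exact sequence of Hecke modules
$$0\to\Sigma\to B_0\to Z\to0 .$$
Finally $\Sigma[\mathfrak m]=0$, because $J_H(N)[\mathfrak m]$ is a sum of copies of $\rho$. Localizing at $\mathfrak m$ proves the lemma. ∎

So we may assume that $J=J_1(N)$. Write $N=Mp^s$ with $p\nmid M$.

### Step 2: reduction to $s\le1$

Suppose that $s\ge2$, and take $H=\{d\equiv\pm1\bmod Mp\}$. The group $H/\pm1$ is a $p$-group, so $\langle d\rangle-1\in\mathfrak m$ for $d\in H$. By Lemma 7.1, $J_H(N)[\mathfrak m]\ne0$.

Let $i\ge2$, and let $g$ be a function for $\Gamma_1(Mp)\cap\Gamma_0(p^i)$. Then $g|T_p$ is the norm of $g(z/p)$ down to $\Gamma_1(Mp)\cap\Gamma_0(p^{i-1})$. Hence $T_p^{s-1}J_H(N)[p]$ lies in the image of $J_1(Mp)[p]$. Since $T_p\notin\mathfrak m$, we get $J_1(Mp)[\mathfrak m]\ne0$.

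By Lemma 4.1 at level $Mp$, the pullback $J_1(Mp)[p]\to J_1(N)[p]$ is injective. So it suffices to prove $r\ge2$ at level $Mp$.

### Step 3: $p$ odd

The determinant of $\rho$ is the mod $p$ cyclotomic character times a character of conductor dividing $N$. It is unramified at $p$, so $s\neq0$. Thus $s=1$, and (W) gives $r\ge2$.

### Step 4: $p=2$

Here $N=M$ or $N=2M$, and $M\ge5$ because $J\neq0$. Let $f=\sum a_nq^n$ be the eigenform of $\mathfrak m$ over $\mathbb F$.

*The form $f$ has level $M$.* Suppose that $N=2M$. Choose a prime $\ell\nmid N$ with $T_\ell\notin\mathfrak m$, as in the proof of Proposition 6.3. Every $x\in J[\mathfrak m]$ is then represented by a function $g=g'|T_\ell$, with $g'$ defined over $W[1/2]$.

Away from the cusps of $\mathcal X'$, the correspondence $T_\ell$ is finite étale of degree $\ell+1$. It preserves each component of the special fibre. So the order of $g$ along either component is $\ell+1$ times that of $g'$, and is therefore even.

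Dividing by an even power of $2$, we make $g$ a unit along $C$. Its divisor on the regular scheme $\mathcal X'$ is still even. Hence $\bar g=g|_C$ has even divisor, and
$$d\bar g/\bar g=f_x\,dq/q$$
is a regular differential on $C=\overline X$. By (5b), $f\in S_2(\Gamma_1(M),\mathbb Z)\otimes\mathbb F$.

The inclusion of this space in $S_2(\Gamma_1(2M),\mathbb Z)\otimes\mathbb F$ respects all Hecke operators, since $T_2=U$ on both. So $f$ is an ordinary eigenform of level $M$.

For either value of $N$, Proposition 6.3 now gives a plane
$$\mathcal E=\mathbb FAh\oplus\mathbb FVh\subset S_2(\Gamma_1(N),\mathbb Z)\otimes\mathbb F .$$
On $\mathcal E$, the operator $T_2$ has $a_2$ as an eigenvalue. Its determinant is $\varepsilon(2)=\det\rho(\mathrm{Frob}_2)=a_2^2$, by (5a). So $T_2$ acts on $\mathcal E$ as a nontrivial Jordan block with eigenvalue $a_2$.

*Conclusion.* We adapt the argument of [W2]. Let $\mathbb T'\subset\mathbb T$ be generated by the $T_\ell$ and $\langle\ell\rangle$ with $\ell\nmid2N$. Let $\mathbb T_{\mathfrak m}$ denote the completion, and put
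$$\mathfrak m'=\mathfrak m\cap\mathbb T',\qquad k'=\mathbb T'/\mathfrak m',\qquad R=\mathbb T_{\mathfrak m}/\mathfrak m'\mathbb T_{\mathfrak m}.$$
The plane $\mathcal E$ is killed by $\mathfrak m^2$ and by $\mathfrak m'$, so it is an $R$-module. On it $k'$ acts by scalars and $T_2$ does not. Hence
$$T_2\notin k'\quad\text{in }R.\tag{5}$$

Put $B=J[2^\infty]_{\mathfrak m}[\mathfrak m']$, a subgroup of $J[2]^{\mathrm{ord}}$. The representation $\rho$ has a model over the finite field $k'$, and by (BLR), $B$ is a sum of copies of that model. So $\mathrm{Frob}_2$ acts on $B$ as a scalar $a\in k'$.

By Lemma 3.2, $(T_2-a)B\subset J^+$. This subgroup is $G$-stable, so it is zero by Theorem 4.2.

Suppose that $r=1$. By Nakayama's lemma, the Pontryagin dual of $J[2^\infty]_{\mathfrak m}$ has two generators over $\mathbb T_{\mathfrak m}$. Its $\mathbb Z_2$-rank is twice that of $\mathbb T_{\mathfrak m}$, so it is free. Thus $B^\vee\cong R^2$, and $T_2=a$ in $R$. This contradicts (5).

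Hence $r\ge2$. Together with Proposition 5.2, this proves Theorem A. ∎

In the scalar case, (4) is therefore an isomorphism. So *every line in $\rho$ is the ordinary line of exactly one copy of $\rho$ in $J[\mathfrak m]$*.

## 8. Proof of Theorem C

Put $\Lambda=\mathbb Z_p[[1+p\mathbb Z_p]]$. By Poincaré duality, $\mathcal H$ is the Pontryagin dual of $\varinjlim_n J_1(Mp^n)[p^\infty]^{\mathrm{ord}}$. We use the following facts from Hida theory [Hi, Oh], recalled in [BMP, §§1, 6, 7].

- The algebra $\mathfrak h$ is finite free over $\Lambda$.
- There is an exact sequence of $\mathfrak h$-modules
$$0\to\mathfrak h\to\mathcal H\to\operatorname{Hom}_\Lambda(\mathfrak h,\Lambda)\to0 .\tag{6}$$
The submodule is $G_p$-stable and unramified, and geometric Frobenius acts on it as $T_p$.
- The span $S$ of $f(q)$ and $f(q^p)$ consists of ordinary $p$-adic cusp forms, and is an $\mathfrak h$-module.

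Since the Hecke polynomial of $f$ at $p$ has a double root, $T_p$ acts on $S$ as a nontrivial Jordan block. The operators prime to $p$ act by scalars. So $S$ is an $\mathfrak h_{\mathfrak p}$-module.

By (BLR), the fibre $\mathcal H_{\mathfrak p}/\mathfrak p\mathcal H_{\mathfrak p}$ is, after extension of scalars, a sum of copies of $\rho_f^\vee$. Let $r$ be their number.

*Upper bound.* Let $\mathfrak m\supset\mathfrak p$ be a maximal ideal. The finite module $\mathcal H/\mathfrak m\mathcal H$ is dual to the increasing union of the $J_1(Mp^n)[\mathfrak m]$. So it equals $J_1(Mp^n)[\mathfrak m]^\vee$ for large $n$. By (5c) and Nakayama's lemma, $\mathcal H_{\mathfrak m}$ is a cyclic $\mathfrak h[G]$-module.

The fibre at $\mathfrak p$ is therefore cyclic over the image of the group algebra, which has dimension $4$. Hence $r\le2$.

*The type is $2r-1$.* Let $\pi$ generate $\mathfrak p\cap\Lambda$. Put $\bar{\mathfrak h}=\mathfrak h_{\mathfrak p}/\pi$ and $\overline{\mathcal H}=\mathcal H_{\mathfrak p}/\pi$. The ring $\bar{\mathfrak h}$ is Artinian local, and (6) gives an exact sequence
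$$0\to\bar{\mathfrak h}\to\overline{\mathcal H}\to\Omega\to0,$$
where $\Omega$ is the dualizing module of $\bar{\mathfrak h}$. In particular $\overline{\mathcal H}$ has twice the length of $\bar{\mathfrak h}$.

Let $e\in\overline{\mathcal H}$ be the image of $1$. The socle of $\bar{\mathfrak h}$ kills $\mathfrak p\overline{\mathcal H}$ but does not kill $e$. So $e\notin\mathfrak p\overline{\mathcal H}$. Therefore $\Omega$ needs exactly $2r-1$ generators. This number is the Cohen–Macaulay type of $\mathfrak h_{\mathfrak p}$.

*Lower bound.* Suppose that $r=1$. Comparing lengths shows that $\overline{\mathcal H}$ is free of rank two, and $e$ is part of a basis.

Let $\mathfrak h'\subset\mathfrak h$ be the $\Lambda$-algebra generated by the $T_\ell$ and $\langle\ell\rangle$ with $\ell\nmid Mp$. Put
$$\mathfrak p'=\mathfrak p\cap\mathfrak h',\qquad k'=\operatorname{Frac}(\mathfrak h'/\mathfrak p'),\qquad R=\mathfrak h_{\mathfrak p}/\mathfrak p'\mathfrak h_{\mathfrak p}.$$
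By (BLR), the $k'[G]$-module $\mathcal H\otimes_{\mathfrak h}R$ becomes a sum of copies of $\rho_f^\vee$ after extension of scalars. So geometric Frobenius at $p$ acts on it by an element of $k'$. It acts on the basis vector $e$ as $T_p$. Hence $T_p\in k'$ in $R$.

But $S$ is an $R$-module on which $k'$ acts by scalars and $T_p$ does not. This is a contradiction.

So $r=2$, and the type is $3$. Finally, $\overline{\mathcal H}$ needs four generators and has only twice the length of $\bar{\mathfrak h}$. So $\mathcal H_{\mathfrak p}$ is not free. ∎

## References

Statement numbers in [CG], [KW] and [W2] refer to the arXiv versions.

- **[BD]** A. Betina, M. Dimitrov, *Geometry of the eigencurve at CM points and trivial zeros of Katz $p$-adic $L$-functions*, Adv. Math. 384 (2021).
- **[BLR]** N. Boston, H. Lenstra, K. Ribet, *Quotients of group rings arising from two-dimensional representations*, C. R. Acad. Sci. Paris 312 (1991).
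- **[BMP]** A. Betina, A. Maksoud, A. Pozzi, *The eigencurve at crystalline points with scalar Frobenius and Gross–Stark regulators*, arXiv preprint (2025).
- **[Bu]** K. Buzzard, appendix to K. Ribet and W. Stein, *Lectures on Serre's conjectures*, IAS/Park City Math. Ser. 9 (2001).
- **[CDT]** F. Calegari, V. Dimitrov, Y. Tang, *The unbounded denominators conjecture*, J. Amer. Math. Soc. 38 (2025).
- **[CG]** F. Calegari, D. Geraghty, *Modularity lifting beyond the Taylor–Wiles method*, Invent. Math. 211 (2018); arXiv:1207.4224.
- **[CLN]** Z. Chi, S. Liu, P. Nie, *On the Manin constant*, arXiv:2610.25672.
- **[CV]** R. Coleman, J. F. Voloch, *Companion forms and Kodaira–Spencer theory*, Invent. Math. 110 (1992).
- **[DI]** F. Diamond, J. Im, *Modular forms and modular curves*, CMS Conf. Proc. 17 (1995).
- **[DR]** P. Deligne, M. Rapoport, *Les schémas de modules de courbes elliptiques*, Lecture Notes in Math. 349 (1973).
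- **[Ed]** B. Edixhoven, *The weight in Serre's conjectures on modular forms*, Invent. Math. 109 (1992).
- **[Gr]** B. Gross, *A tameness criterion for Galois representations associated to modular forms (mod $p$)*, Duke Math. J. 61 (1990).
- **[Hi]** H. Hida, *Galois representations into $\mathrm{GL}_2(\mathbb Z_p[[X]])$ attached to ordinary cusp forms*, Invent. Math. 85 (1986).
- **[Ka]** N. Katz, *$p$-adic properties of modular schemes and modular forms*, Lecture Notes in Math. 350 (1973).
- **[KhW]** C. Khare, J.-P. Wintenberger, *Serre's modularity conjecture (I)*, Invent. Math. 178 (2009).
- **[Ki]** L. Kilford, *Some non-Gorenstein Hecke algebras attached to spaces of modular forms*, J. Number Theory 97 (2002).
- **[KW]** L. Kilford, G. Wiese, *On the failure of the Gorenstein property for Hecke algebras of prime weight*, Experiment. Math. 17 (2008); arXiv:math/0612317.
- **[Ma]** B. Mazur, *Modular curves and the Eisenstein ideal*, Publ. Math. IHÉS 47 (1977).
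- **[MR]** B. Mazur, K. Ribet, *Two-dimensional representations in the arithmetic of modular curves*, Astérisque 196–197 (1991).
- **[N+]** F. Najman, P. Nie, J. Wei, W. Zhu, K. Zou, *Rational torsion of modular Jacobians*, arXiv:2612.16634.
- **[Oh]** M. Ohta, *Ordinary $p$-adic étale cohomology groups attached to towers of elliptic modular curves II*, Math. Ann. 318 (2000).
- **[Va]** V. Vatsal, *Multiplicative subgroups of $J_0(N)$ and applications to elliptic curves*, J. Inst. Math. Jussieu 4 (2005).
- **[W1]** G. Wiese, *Dihedral Galois representations and Katz modular forms*, Doc. Math. 9 (2004).
- **[W2]** G. Wiese, *Multiplicities of Galois representations of weight one*, Algebra Number Theory 1 (2007); arXiv:math/0612318.
- **[Wi]** A. Wiles, *Modular elliptic curves and Fermat's Last Theorem*, Ann. of Math. 141 (1995).
- **[Wo]** K. Wohlfahrt, *An extension of F. Klein's level concept*, Illinois J. Math. 8 (1964).
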